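\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ih}{\tfrac i2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\adj}{adj}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

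\title[Logarithmic corrections for the random-cluster model with $q=4$]{Logarithmic corrections for the planar random-cluster model with cluster-weight $q=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From a determinant formula for loops on a cylinder, we obtain the one-arm probability, the two-arm probability and the mixing rate of the critical planar random-cluster model at $q=4$, up to multiplicative constants. This proves the logarithmic corrections predicted for the four-state Potts model and for the Heisenberg antiferromagnetic chain.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The four-state Potts model lies at the border between continuous and discontinuous phase transitions. In 1980, Nauenberg and Scalapino \cite{NS} and Cardy, Nauenberg and Scalapino \cite{CNS} argued that a marginal perturbation multiplies its power laws by explicit powers of a logarithm; see also \cite{SS}. The same mechanism was later predicted to govern the spin-$\frac12$ Heisenberg chain \cite{AGSZ,SFS}.

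The power laws themselves were established recently. Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} proved that the six-vertex height function converges to the Gaussian Free Field. From this, Chen, Duminil-Copin, He, Jacopin, Krachun, Manolescu and Xia \cite{Chen} derived the critical exponents of the random-cluster model with $q=4$, with an error $o(1)$ in each exponent. The loops have since been shown to converge to CLE(4) \cite{ADHLM,OAI}, and the thermal exponents have been found for $1<q<4$ \cite{Pei}. A scaling limit, however, describes each bounded range of scales only up to a factor $1+o(1)$, and does not detect a power of the logarithm. To our knowledge the logarithmic corrections have remained conjectural; see for instance the discussion in \cite{Bax}.

We prove them here, with bounds that are sharp up to constants. The argument uses no scaling limit. We compute three observables exactly on a cylinder, and compare them with their planar counterparts by means of crossing estimates.

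\subsection{Main results for the random-cluster model}
On a finite subgraph $G$ of $\Z^2$ with boundary condition $\xi$, the measure $\phi^\xi_{G,p}$ gives $\omega\in\{0,1\}^{E(G)}$ a probability proportional to $(\frac p{1-p})^{|\omega|}4^{k(\omega^\xi)}$. Here $|\omega|$ counts open edges, and $k(\omega^\xi)$ counts clusters after the wirings of $\xi$. The superscripts $1$ and $0$ stand for wired and free conditions. There is a unique infinite-volume measure $\phi_p$, and the critical point is $p_c=2/3$. We omit $p$ when $p=p_c$.

Let $\mathbf C$ be the cluster of the origin. Put $\theta(p)=\phi_p[|\mathbf C|=\infty]$ and $\chi(p)=\phi_p[|\mathbf C|\one_{|\mathbf C|<\infty}]$. Let $\xi(p)$ be the correlation length and $f(p)$ the free energy. The symbol $\asymp$ means that the ratio of the two sides lies between two positive constants.

\begin{theorem}\label{thm:thermo}
Let $q=4$. For $t=|p-p_c|>0$ small enough, $|x|\ge2$ and $n\ge2$,
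\begin{align*}
|f''(p)|&\asymp t^{-2/3}(\log\tfrac1t)^{-1},&\theta(p)&\asymp t^{1/12}(\log\tfrac1t)^{-1/8}\quad(p>p_c),\\
\chi(p)&\asymp t^{-7/6}(\log\tfrac1t)^{3/4},&\xi(p)&\asymp t^{-2/3}(\log\tfrac1t)^{1/2},\\
\phi[0\lra x]&\asymp|x|^{-1/4}(\log|x|)^{-1/8},&\phi[|\mathbf C|\ge n]&\asymp(n\log n)^{-1/15}.
\end{align*}
\end{theorem}

These estimates come from three critical quantities. Let $\Lambda_N=[-N,N]^2$, let $e$ be an edge at the origin, and let $\overset*\lra$ denote connection in the dual configuration. Set
\[
\pi_1(N)=\phi[0\lra\partial\Lambda_N],\quad
\pi_2(N)=\phi[0\lra\partial\Lambda_N,\ (\tfrac12,\tfrac12)\overset*\lra\Lambda_N^c],\quad
\Delta(N)=\phi^1_{\Lambda_N}[\omega_e]-\phi^0_{\Lambda_N}[\omega_e].
\]

\begin{theorem}\label{thm:main}
For the critical random-cluster model on $\Z^2$ with $q=4$, and all $N\ge2$,
\begin{align}
\pi_1(N)&\asymp N^{-1/8}(\log N)^{-1/16},\label{eq:a1}\\
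\pi_2(N)&\asymp N^{-1/2}(\log N)^{1/4},\label{eq:a2}\\
\Delta(N)&\asymp N^{-1/2}(\log N)^{-3/4}.\label{eq:a3}
\end{align}
\end{theorem}

This sharpens \cite[Theorem 1.2]{Chen}, where the right-hand sides are $N^{-1/8+o(1)}$, $N^{-1/2+o(1)}$ and $N^{-1/2+o(1)}$. In particular, $\pi_2$ and $\Delta$ share an exponent but differ by a factor of order $\log N$. We do not prove that the ratios of the two sides converge.

Theorem \ref{thm:thermo} follows by substitution into the scaling relations of Duminil-Copin and Manolescu \cite[Sections 1.3 and 1.4]{DM}. With $\xi=\xi(p)$ and $r(n)=\min\{r:r^2\pi_1(r)\ge n\}$, these read
\begin{gather*}
\xi^2\Delta(\xi)\asymp t^{-1},\qquad|f''(p)|\asymp\sum_{\ell\le\xi}\ell\Delta(\ell)^2,\qquad\theta(p)\asymp\pi_1(\xi),\qquad\chi(p)\asymp\xi^2\pi_1(\xi)^2,\\
\phi[0\lra x]\asymp\pi_1(|x|)^2,\qquad\phi[|\mathbf C|\ge n]\asymp\pi_1(r(n)).
\end{gather*}

\subsection{Main results for the four-state Potts model and the Heisenberg chain}
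The Potts model weights $\sigma\in\{1,2,3,4\}^V$ by $\exp(\beta\sum_{x\sim y}\one_{\sigma_x=\sigma_y}+\beta h\sum_x\one_{\sigma_x=1})$. Let $m(\beta,h)=\mathbb P_{\beta,h}[\sigma_0=1]-\frac14$ and $m^*(\beta)=m(\beta,0^+)$. Write again $f,\chi,\xi$ for the free energy, susceptibility and correlation length at $h=0$.

\begin{theorem}
For the four-state Potts model on $\Z^2$, with $t=|\beta-\beta_c|$ and $h$ small and positive, and $|x|\ge2$,
\begin{align*}
|f''(\beta)|&\asymp t^{-2/3}(\log\tfrac1t)^{-1},&m^*(\beta)&\asymp t^{1/12}(\log\tfrac1t)^{-1/8}\quad(\beta>\beta_c),\\
\chi(\beta)&\asymp t^{-7/6}(\log\tfrac1t)^{3/4}\quad(\beta<\beta_c),&\xi(\beta)&\asymp t^{-2/3}(\log\tfrac1t)^{1/2}\quad(\beta<\beta_c),\\
\mathbb P_{\beta_c,0}[\sigma_0=\sigma_x]-\tfrac14&\asymp|x|^{-1/4}(\log|x|)^{-1/8},&m(\beta_c,h)&\asymp h^{1/15}(\log\tfrac1h)^{-1/15}.
\end{align*}
\end{theorem}

The first five estimates are Theorem \ref{thm:thermo} read through the Edwards--Sokal coupling. The last one follows from \eqref{eq:a1} and the relation $m(\beta_c,h)\asymp\pi_1(r(1/h))$ of \cite{DM}.

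The two-arm estimate also gives the law predicted in \cite{AGSZ,SFS}. Here $\vec\sigma=(\sigma^x,\sigma^y,\sigma^z)$ are the Pauli matrices.

\begin{theorem}\label{thm:heis}
In the ground state of $\sum_j\vec\sigma_j\cdot\vec\sigma_{j+1}$ on a ring of even length $L$, uniformly in $L$ and $2\le r\le L/2$,
\[
(-1)^r\langle\sigma_0^z\sigma^z_r\rangle\asymp\frac{\sqrt{\log r}}r.
\]
\end{theorem}

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects the tools and defines cylinder observables $\widetilde\pi_1$, $\widetilde\pi_2$ and $\widetilde\Delta$. Section \ref{sec:formula} expresses the law of the number of loops around a point as a ratio of determinants indexed by Bethe roots, and locates these roots. They fill an interval of length $\frac2\pi\log L$, where $L$ is the circumference. The determinants are therefore close to Wiener--Hopf determinants on this interval. Their exponential growth gives the powers of $L$, and the singularities of their symbols give the powers of $\log L$. Sections \ref{sec:one}, \ref{sec:two} and \ref{sec:delta} prove \eqref{eq:a1}, \eqref{eq:a2} and \eqref{eq:a3}.

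Several ingredients have precedents. Determinants with the kernel used below appear in the form factors of \cite{KKMST,DGK}, and overlaps between twisted Heisenberg chains are computed in \cite{KMNT,BH}. Our derivation uses Sklyanin's separation of variables \cite{Skl}. We identify the Bethe roots by a deformation argument, in the spirit of Yang and Yang \cite{YY}, and estimate them through the usual counting function, as in \cite{Koz}. The conserved quantity of Section \ref{sec:delta} is a lattice version of L\"uscher's non-local charge \cite{Lus}. The percolation estimates in that section adapt those of \cite{DM} and \cite[Section 6]{Chen}. An exact strip formula is combined with crossing estimates, for a boundary exponent at $q=1$, in \cite{Zhou}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Constants $c,C$, and those implicit in $\asymp$, $\lesssim$, $\gtrsim$ and $O(\cdot)$, do not depend on the sizes involved. We write $\|\cdot\|_1$ for the trace norm, and $A_I$ for the principal submatrix of $A$ indexed by $I$. The Cauchy kernel is $p_s(x)=\frac s{\pi(x^2+s^2)}$, with Fourier transform $e^{-s|\omega|}$.

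\subsection{Qualitative properties of the critical phase}
Besides the FKG inequality and self-duality, we use the following results of \cite{DST,DM}. They hold equally on a cylinder of circumference $L$, where a band of height $L$ plays the role of an annulus.

\begin{enumerate}
\item[(RSW)] A rectangle of bounded aspect ratio, at macroscopic distance from the boundary, is crossed with probability at least $c$, for all boundary conditions. Arms can be separated and extended at bounded cost. In particular $\pi_1$, $\pi_2$ and $\Delta$ change by bounded factors when $N$ is doubled.
\item[(Mix)] If an annulus of modulus at least $c$ separates the edges on which $A$ and $A'$ depend, then $\phi[A\cap A']\asymp\phi[A]\phi[A']$. Changing the boundary conditions beyond the annulus changes the probability of $A$ by a bounded factor.
\item[(Piv)] The probability $\pi_4(r,R)$ of four alternating arms across $\Lambda_R\setminus\Lambda_r$ satisfies $\Delta(r)\pi_4(r,R)\lesssim(r/R)^c\Delta(R)$; see \cite[Theorem 1.6(ii),(iv)]{DM}.
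\item[(Flo)] For large $R$, an exploration of $\Lambda_{2R}\setminus\Lambda_R$ produces a \emph{double four-petal flower domain} with probability at least $c$. This consists of unexplored regions $\cF_{\rm in}\supset\Lambda_R$ and $\cF_{\rm out}\supset\Lambda_{2R}^c$. Each is bounded by four alternating primal and dual arcs, the petals, whose endpoints are at mutual distances of order $R$. Each inner petal is joined to the corresponding outer one by a path of its type. If the two primal petals of $\cF_{\rm in}$ are wired separately in $\xi$ and together in $\xi'$, then the central edge $e$ satisfies
\[
\phi^{\xi'}_{\cF_{\rm in}}[\omega_e]-\phi^{\xi}_{\cF_{\rm in}}[\omega_e]\gtrsim\Delta(R).
\]
See \cite[Lemma 3.4 and Section 4]{DM}.
\end{enumerate}

\subsection{Loop representation on a cylinder}\label{sec:loops}
Draw the medial lattice with horizontal and vertical edges, and roll it into a cylinder with $L=2M$ vertices per row. Its faces are alternately primal and dual vertices, and each of its vertices carries an edge of the random-cluster model. At a medial vertex, the loops join either west to north and south to east (type I), or west to south and east to north (type II). The critical model gives weight $2$ to every loop. We keep this weight for contractible loops, and give non-contractible loops the weight
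\[
\nu=2\cos\alpha,\qquad\alpha\in[0,\pi/2].
\]

A horizontal line between two rows meets $L$ edges and $L$ faces. The loops below it induce a \emph{link pattern}, that is, a non-crossing pairing of these edges drawn on the lower half-cylinder, up to isotopy. For $u,\zeta_1,\dots,\zeta_L\in\C$, let $\cT(u)$ be the matrix on link patterns that adds one row. The $j$th vertex has weight $\frac12-i(u-\zeta_j)$ for type I and $\frac12+i(u-\zeta_j)$ for type II, and closed loops are replaced by their weights. By the Yang--Baxter equation, the matrices $\cT(u)$ commute.

Suppose that all $\zeta_j$ lie in $i(-\frac12,\frac12)$. Then $\cT(0)$ is nonnegative and irreducible, even for $\nu=0$. Indeed, every pattern leads to, and can be built from, a pattern of $M$ short arcs without closing a non-contractible loop. The Perron--Frobenius vector $\psi$ therefore satisfies $\cT(u)\psi=\tau(u)\psi$ for a polynomial $\tau$, and both depend continuously on the parameters. Gluing $\psi$ to its analogue for the upper half-cylinder defines a probability measure $\mu_\nu$ on loop configurations of the infinite cylinder. Unless stated otherwise, $\zeta=0$. Then $\mu_\nu$ is invariant under translations and under horizontal and vertical reflections of the medial lattice.

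For $\nu>0$ the matrix $\cT(0)$ is aperiodic. For $\nu=0$ it has period two: the faces not enclosed by any arc of a pattern have positions of the same parity, and each row changes this parity. Accordingly $\psi=\psi_0+\psi_1$, where $\psi_1$ is a translate of $\psi_0$ and $\cT(u)\psi_s=\tau(u)\psi_{1-s}$. Under $\mu_0$, the two ends of the cylinder are joined by a primal cluster or by a dual one, each with probability $\frac12$. Call the first event $\cC$.

Let $\cN$ be the number of contractible loops surrounding a given face, and let $e$ be a given primal edge. Define
\[
\widetilde\pi_1(L)=\mu_0[\cN=0],\qquad
\widetilde\pi_2(L)=\lim_{\nu\searrow0}\nu^{-1}\mu_\nu[(-1)^\cN],\qquad
\widetilde\Delta(L)=\big|2\mu_0[\omega_e\,|\,\cC]-1\big|.
\]
To interpret $\widetilde\pi_2$, consider the two faces beside a medial edge. If the edge lies on a contractible loop, their values of $\cN$ differ by one. Otherwise both values vanish. Hence
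\begin{equation}\label{eq:parity}
\mu_\nu[(-1)^\cN]=\mu_\nu[\text{a given medial edge lies on a non-contractible loop}].
\end{equation}

\subsection{Spin representation}\label{sec:spin}
Let $\mathsf P_{0j}$ exchange the factors $0$ and $j$ of $\C^2\otimes(\C^2)^{\otimes L}$. For $\Omega\in SL_2(\C)$ of trace $\nu$, put
\[
\mathsf L_j(u)=u-\zeta_j-\ih+i\mathsf P_{0j},\quad\mathsf T=\mathsf L_L\cdots\mathsf L_1,\quad t(u)=\tr_0(\Omega\mathsf T(u)),\quad\varphi(u)=\prod_j(u-\zeta_j).
\]
We recall the correspondence with loops \cite{BKW}. Orient the medial edges so that primal faces lie on their left. On edges pointing left or down, identify $\C^2$ with its dual using the singlet ${\uparrow\downarrow}-{\downarrow\uparrow}$. The pairings of types I and II then become $\mathsf P$ and $\mathsf P-1$, and
\begin{equation}\label{eq:tile}
\mathsf L_j(u)=i\big[(\tfrac12-i(u-\zeta_j))\mathsf P_{0j}+(\tfrac12+i(u-\zeta_j))(\mathsf P_{0j}-1)\big].
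\end{equation}
A contraction of these tensors is thus a sum over loop configurations. Each loop contributes the trace of the product of the matrices inserted along it. On an edge pointing left or down, a matrix acts through its adjugate, which is its inverse if it lies in $SL_2(\C)$ and its negative if it is traceless.

In particular, send each arc of a link pattern to a singlet oriented from its even to its odd endpoint, with $\Omega^{\pm1}$ inserted when it crosses the seam between columns $L$ and $1$. This intertwines $\cT(u)$ with $t(u)$, since the factor $i^L$ cancels the reversal of $M$ singlets from one row to the next. The two Perron--Frobenius vectors become right and left eigenvectors $|\Psi\rangle$ and $\langle\Psi|$ of $t(u)$. Their pairing is positive, and we normalise it to $1$. It follows that $\tau(u)=\nu u^L+O(u^{L-1})$.

We use two classical consequences of the Yang--Baxter equation \cite{KBI,Skl}. First, the $t(u)$ commute, and their eigenvalues satisfy
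\begin{equation}\label{eq:inv}
\tau(u+\ih)\,\tau(u-\ih)\equiv\varphi(u+i)\,\varphi(u-i)\pmod{\varphi(u)}.
\end{equation}
Second, write $\mathsf T_{ab}$ for the entries of $\mathsf T$ in the factor $0$. For $s\in\{\pm1\}^L$, let $x_j^s=\zeta_j-\frac i2s_j$.

\begin{enumerate}
\item[(SoV)] If the $\zeta_j$ are small and distinct, the operators $\mathsf T_{11}(u)$ are simultaneously diagonalisable, with simple eigenvalues $\prod_j(u-x^s_j)$ and spectral projectors $\Pi_s$. On the range of $\Pi_s$ we have $\sum_j\sigma^z_j=\sum_js_j$. For $a\ne b$, the operator $\Pi_s\mathsf T_{ab}(u)\Pi_{s'}$ vanishes unless $s$ and $s'$ differ in exactly one coordinate $j$. In that case it equals $\prod_{k\ne j}(u-x_k^s)$ times an operator independent of $u$.
\end{enumerate}

\subsection{Two technical lemmas for determinants}

\begin{lemma}\label{lem:pert}
Let $k$ be a bounded operator with $\Re k\ge c-1$, where $0<c\le1$. Let $\cK,\cK'$ be trace class with $0\le\cK,\cK'\le1$. Then
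\[
\big|\log|\det(1+k\cK)|-\log|\det(1+k\cK')|\big|\le C(c,\|k\|)\,\|\cK-\cK'\|_1.
\]
\end{lemma}

\begin{proof}
We have $\Re(1+\cK^{1/2}k\cK^{1/2})\ge c$. So $(1+k\cK)^{-1}=1-k\cK^{1/2}(1+\cK^{1/2}k\cK^{1/2})^{-1}\cK^{1/2}$ has bounded norm. The same holds along the segment from $\cK$ to $\cK'$. Differentiate the logarithm of the determinant along this segment.
\end{proof}

Let $W_\ell(a)$ be the compression to $L^2(0,\ell)$ of the Fourier multiplier $a(\omega)$, and put
\[
\cW_\gamma(\ell)=\big|\det W_\ell(1+e^{i\gamma\sgn\omega-|\omega|})\big|.
\]
The next lemma is of Fisher--Hartwig type. We derive it from classical results.

\begin{lemma}\label{lem:WH}
For $\ell\ge2$,
\[
\cW_0(\ell)\asymp e^{\pi\ell/12},\qquad\cW_{\pi/2}(\ell)\asymp e^{\pi\ell/48}\,\ell^{-1/16},\qquad\cW_\pi(\ell)\asymp e^{-\pi\ell/6}\,\ell^{1/4}.
\]
\end{lemma}

\begin{proof}
For $\gamma=0$ and $\gamma=\pi$ we follow Kac \cite{Kac}. The operator $A=W_\ell(e^{-|\omega|})$ has kernel $p_1(x-y)$. Hence
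\[
\tr A^n=p_n(0)\,\mathbb E[(\ell-R_n)_+],\qquad p_n(0)=\tfrac1{\pi n},
\]
where $R_n$ is the range of the $n$-step Cauchy bridge $(S_k)$. Kac's identity $\mathbb E[\max_kS_k]=\sum_k\frac1k\mathbb E[S_k^+]$, valid for exchangeable increments, gives
\[
p_n(0)\mathbb E[R_n]=\sum_{k=1}^{n-1}\frac2k\int_0^\infty xp_k(x)p_{n-k}(x)\,dx=\frac1{\pi^2}\sum_{k=1}^{n-1}\frac{\log(k/(n-k))}{2k-n}=\frac14+O\Big(\frac{\log2n}n\Big).
\]
The middle expression is obtained by symmetrising in $k\lra n-k$, and it is a Riemann sum for $\pi^{-2}\int_0^1\frac{\log(s/(1-s))}{2s-1}ds=\frac14$. Stopping when $|S_k|$ first exceeds $x$ shows that $\mathbb P[R_n>2x]\le n^2/x^2$. So $\mathbb E[(R_n-\ell)_+]\lesssim n^2/\ell$. Therefore
\[
\tr A^n=\frac\ell{\pi n}-\frac14\one_{n\le\ell}+\epsilon_n,
\]
where $|\epsilon_n|\lesssim\frac{\log2n}n+\frac n\ell$ for $n\le\ell$, and $|\epsilon_n|\le\frac\ell n$ for $n>\ell$. Thus $\sum_n|\epsilon_n|/n\lesssim1$. Both claims follow from $\log\det(1\pm A)=-\sum_n\frac{(\mp1)^n}n\tr A^n$.

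For $\gamma=\pi/2$, let $\eta$ be a smooth even cutoff with values in $[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$. Write
\[
\log(1+i\sgn(\omega)e^{-|\omega|})=g_1+g_2,\qquad g_1=\tfrac{i\pi}4\sgn(\omega)\eta(\omega).
\]
Then $g_2$ is continuous and integrable, $g_2'$ has bounded variation, and $\frac1{2\pi}\int g_2=\frac\pi{48}$. In particular $g_2$ lies in the Besov space $B^1_{1,1}$. By Peller's criterion \cite[Chapter 6]{Pel}, the commutator of the multiplier $g_2$ with the projection onto a half-line is trace class. With $a_s=e^{g_1+sg_2}$ and $0\le s\le1$, this gives $\|W_\ell(a_sg_2)-W_\ell(a_s)W_\ell(g_2)\|_1\lesssim1$. Since $|\arg a_s|\le\frac\pi4$ and $|a_s|\ge1$, the inverse of $W_\ell(a_s)$ is uniformly bounded. Hence
\[
\tfrac d{ds}\log\det W_\ell(a_s)=\tr W_\ell(g_2)+O(1)=\tfrac{\pi\ell}{48}+O(1).
\]

It remains to show that $|\det W_\ell(e^{g_1})|\asymp\ell^{-1/16}$. Let $k=e^{g_1}-1$, acting by multiplication on $L^2[-1,1]$. The determinant equals $\det(1+k\cK)$, where $\cK$ has kernel $\frac{e^{i\ell y}-1}{2\pi iy}$ with $y=\omega-\omega'$. By Lemma \ref{lem:pert} we may assume that $\ell$ is an integer. Replacing $y$ by $2\sin(y/2)$ in the denominator gives an operator $\cK'$ for which $\det(1+k\cK')$ is the $\ell\times\ell$ Toeplitz determinant with symbol $e^{g_1}$. The kernel of $\cK-\cK'$ is $e^{i\ell y}-1$ times a fixed smooth function, so its trace norm is bounded. Lemma \ref{lem:pert} shows that the two determinants are comparable.

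On $(0,2\pi)$ the Toeplitz symbol is $e^{V(\omega)+ib(\omega-\pi)}$, with $b=-\frac14$ and $V$ smooth, periodic and of mean zero. For such symbols with $|b|<\frac12$, the determinant is asymptotic to a nonzero constant times $\ell^{-b^2}$ \cite[Theorem 1.1]{DIK}.
\end{proof}

\section{The determinant formula and its implications}\label{sec:formula}

\subsection{The Bethe roots}
Put $a(u)=\varphi(u+\ih)$ and $d(u)=\varphi(u-\ih)$. For a polynomial $P$, define Baxter's operator
\[
\cB_\gamma P(u)=e^{i\gamma}a(u)P(u-i)+e^{-i\gamma}d(u)P(u+i)-\tau(u)P(u).
\]

\begin{proposition}\label{prop:roots}
Let $\zeta=0$ and $\alpha\in(0,\pi/2]$. There are real numbers $\lambda_1<\dots<\lambda_M$, continuous in $\alpha$, such that $Q=\prod_j(u-\lambda_j)$ and $\widetilde Q=\prod_j(u+\lambda_j)$ satisfy $\cB_\alpha Q=\cB_{-\alpha}\widetilde Q=0$. The zeros of $\widetilde Q$ satisfy $\widetilde\lambda_1<\lambda_1<\dots<\widetilde\lambda_M<\lambda_M$. Consequently
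\[
\Phi(u):=\frac{\widetilde Q(u)}{Q(u)}=1+\sum_j\frac{v_j}{u-\lambda_j}\qquad\text{with all }v_j>0.
\]
\end{proposition}

\begin{proof}
We deform the model by taking $\zeta_j=(-1)^ji\vartheta$ with $0\le\vartheta<\frac12$, so that $\varphi=(u^2+\vartheta^2)^M$. For small real $y$, the number $\tau(iy)$ is the Perron--Frobenius eigenvalue of $\cT(iy)$. The reflection $j\mapsto1-j$ exchanges $\cT(iy)$ and $\cT(-iy)$. Hence $\tau$ is even and has real coefficients.

\emph{Existence and uniqueness of $Q$.} By counting dimensions, some $Q\ne0$ of degree at most $L$ satisfies
\[
\tau(u+\ih)Q(u+\ih)\equiv e^{i\alpha}\varphi(u+i)Q(u-\ih)\pmod{\varphi(u)}.
\]
This says that $d$ divides $\cB_\alpha Q$. Multiply by $\tau(u-\ih)$, use \eqref{eq:inv}, and cancel $\varphi(u+i)$, which is coprime to $\varphi(u)$. The result says that $a$ divides $\cB_\alpha Q$. The polynomials $a$ and $d$ are coprime and $\deg\cB_\alpha Q<2L$, so $\cB_\alpha Q=0$.

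If $P$ is monic of degree $n$, the coefficient of $u^{L+n-1}$ in $\cB_\alpha P$ is $2(n-M)\sin\alpha$. So every nonzero solution has degree $M$, and the monic solution $Q$ is unique. By uniqueness it has real coefficients, and by compactness it is continuous in $(\vartheta,\alpha)$. Since $\tau$ is even, $\widetilde Q(u)=(-1)^MQ(-u)$ solves $\cB_{-\alpha}\widetilde Q=0$.

\emph{No common real zero.} Let $W(u)=e^{-i\alpha}Q(u+\ih)\widetilde Q(u-\ih)-e^{i\alpha}Q(u-\ih)\widetilde Q(u+\ih)$. Eliminating $\tau$ shows that the rational function $W/\varphi$ is $i$-periodic. Hence $W=-2i\sin(\alpha)\varphi$. A common real zero $\lambda$ of $Q$ and $\widetilde Q$ would give $\varphi(\lambda+\ih)=0$, which is impossible. The property that the zeros are real and strictly interlaced in the stated order is therefore both open and closed in $(\vartheta,\alpha)$. It suffices to check it at one point.

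\emph{The limit $\vartheta\to\frac12$.} Fix $\alpha<\pi/2$. At $\vartheta=\frac12$ the vertex types alternate deterministically. Then $\cT(0)$ has rank one, with eigenvalue $\nu>0$. So $\tau$, and with it $Q$, extends continuously to $\vartheta=\frac12$. There $u^M$ divides $a$ and $d$ while $\tau(0)\ne0$, which forces $Q=u^M$. Now put $\epsilon=\frac12-\vartheta$ and evaluate $\cB_\alpha Q=0$ at $u=\epsilon s$. As $\epsilon\to0$,
\[
\epsilon^{-M}Q(\epsilon s)\longrightarrow\nu^{-1}\big(e^{i\alpha}(s+i)^M+e^{-i\alpha}(s-i)^M\big).
\]
The limit has zeros $\cot\frac{(k-1/2)\pi-\alpha}M$, for $1\le k\le M$. For $\widetilde Q$, replace $\alpha$ by $-\alpha$. These two sets interlace in the stated order.
\end{proof}

\subsection{The determinant formula}
From now on the $\lambda_j$ are those of Proposition \ref{prop:roots}. Define
\begin{gather*}
K_\gamma(x)=\frac{ie^{i\gamma}}{x+i}-\frac{ie^{-i\gamma}}{x-i}=\int_\R e^{i\gamma\sgn\omega-|\omega|+i\omega x}d\omega,\qquad D(x)=\frac L{x^2+\frac14}-\sum_kK_0(x-\lambda_k),\\
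D_j=D(\lambda_j),\qquad G_\gamma=\big(D_j\one_{j=k}+K_\gamma(\lambda_j-\lambda_k)\big)_{j,k\le M}.
\end{gather*}
Note that $K_0=-K_\pi=2\pi p_1$. The matrix $G_0$ is the Gaudin matrix.

Let $U(u)=e^{i\alpha}a(u)Q(u-i)$, which has no real zero. On the real line $\tau Q=U+\overline U$ and $(\arg U)'=-D/2$. So $\overline U(\lambda_j)=-U(\lambda_j)$ and $(\tau Q)'(\lambda_j)=-iU(\lambda_j)D_j$. It follows that
\begin{equation}\label{eq:res}
\cB_{\alpha-\gamma}(FQ)(\lambda_j)=iU(\lambda_j)\big[(G_\gamma y)_j-2y_0\sin\gamma\big]\qquad\text{for }F=y_0+\sum_{k=1}^M\frac{y_k}{u-\lambda_k}.
\end{equation}
Taking $F=\Phi$ and $\gamma=2\alpha$ gives
\begin{equation}\label{eq:null}
G_{2\alpha}v=2\sin(2\alpha)\,\one.
\end{equation}

\begin{theorem}[Determinant formula]\label{thm:det}
For $\alpha\in(0,\pi/2]$ we have $\det G_0\ne0$, and for every $\gamma$,
\[
\mu_\nu\big[(\cos\gamma)^\cN\big]=\frac{\det G_\gamma}{\det G_0}.
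\]
\end{theorem}

For example, when $L=2$ we have $\lambda_1=\frac12\tan\frac\alpha2$, and both sides equal $\frac{1+\nu+\cos\gamma}{2+\nu}$.

\begin{proof}
\emph{Step 1: a determinant of size $L$.} Take the $\zeta_j$ small, distinct and purely imaginary. Put $z=e^{i\gamma}$ and
\[
\Omega=\begin{pmatrix}\nu&-1\\1&0\end{pmatrix},\qquad g=\begin{pmatrix}z^{-1/2}&0\\0&z^{1/2}\end{pmatrix}.
\]
Insert $g$ on all the edges that meet one horizontal line. This line crosses the seam in a single face. A contractible loop around this face contributes $\tr(\Omega g\Omega^{-1}g^{-1})=2\cos\gamma$, and all other loops keep their weights. By (SoV),
\[
\mu_\nu[(\cos\gamma)^\cN]=\langle\Psi|g^{\otimes L}|\Psi\rangle=\sum_sz^{-\sum_js_j/2}\,\ell_s,\qquad\ell_s:=\langle\Psi|\Pi_s|\Psi\rangle.
\]
Here $t=\nu\mathsf T_{11}+\mathsf T_{12}-\mathsf T_{21}$. Let $s$ and $s'$ differ only at $j$, and write $\Pi_st(u)\Pi_{s'}=\prod_{k\ne j}(u-x_k^s)\,O$. By (SoV), $\Pi_st(x_j^s)=\Pi_st(x_j^s)\Pi_{s'}$ and $t(x_j^{s'})\Pi_{s'}=\Pi_st(x_j^{s'})\Pi_{s'}$. Therefore
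\[
\frac{\tau(x_j^s)\,\ell_s}{\prod_{k\ne j}(x_j^s-x_k^s)}=\langle\Psi|O|\Psi\rangle=\frac{\tau(x_j^{s'})\,\ell_{s'}}{\prod_{k\ne j}(x_j^{s'}-x_k^{s'})}.
\]
The values $\tau(\zeta_j\pm\ih)$ are nonzero by \eqref{eq:inv}. So $\ell_s$ is proportional to $\prod_{j<k}(x_k^s-x_j^s)/\prod_j\tau(x_j^s)$.

For a polynomial $R$ of degree less than $L$, set
\[
X_zR=\frac R\tau(u-\ih)+z\,\frac R\tau(u+\ih).
\]
By multilinearity, the sum over $s$ is proportional to $z^{-M}\det\big((X_zu^{k-1})(\zeta_j)\big)_{j,k}$, with a factor independent of $z$. Divide by the Vandermonde determinant of $\zeta$ and let $\zeta\to0$. Viewing $X_z$ as a linear map into $\C[u]/(u^L)$, we obtain
\begin{equation}\label{eq:X}
\mu_\nu[(\cos\gamma)^\cN]\,\det X_1=z^{-M}\det X_z.
\end{equation}
The polynomial $\det X_z$ has degree at most $L$ and does not vanish at $z=0$. Hence \eqref{eq:X} forces $\det X_1\ne0$.

\emph{Step 2: reduction to size $M$.} The polynomial $z^M\det G_\gamma$ has degree exactly $L$ and does not vanish at $z=0$, because its extreme coefficients are Cauchy determinants. It therefore suffices to prove that it divides $\det X_z$.

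Fix $z_0\ne0$ and work over the ring $\C[z]/(z-z_0)^n$, with $n$ large. By the Smith normal form, the order of vanishing of either determinant at $z_0$ is the complex dimension of the kernel of the corresponding matrix over this ring. We construct a linear injection of $\ker G_\gamma$ into $\ker X_z$.

Let $G_\gamma y=0$, and put $F=\sum_ky_k/(u-\lambda_k)$ and $P=FQ$. By \eqref{eq:res}, $\cB_{\alpha-\gamma}P=RQ$ for a polynomial $R$ of degree less than $L$. Divide this identity by $\tau Q$ near $\pm\frac i2$, where $d$ or $a$ vanishes to order $L$, and use $\cB_\alpha Q=0$. Modulo $u^L$, this gives
\[
\frac R\tau(u+\ih)\equiv z^{-1}F(u-\ih)-F(u+\ih),\qquad\frac R\tau(u-\ih)\equiv zF(u+\ih)-F(u-\ih).
\]
Hence $X_zR=0$. If $R=0$, then $zP(u+\ih)Q(u-\ih)-P(u-\ih)Q(u+\ih)$ is divisible by $u^L$. Its degree is less than $L$, so it vanishes. Evaluating at $u=\lambda_j+\ih$ gives $P(\lambda_j)=0$ for all $j$, and so $y=0$.
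\end{proof}

\subsection{Location of the roots}\label{sec:location}
In this subsection $\alpha=\pi/2$ and $L$ is large. Equation \eqref{eq:null} becomes $G_\pi v=0$, that is,
\begin{equation}\label{eq:Dv}
D_jv_j=\sum_kK_0(\lambda_j-\lambda_k)v_k=-2\Im\Phi(\lambda_j+i).
\end{equation}
The term $k=j$ alone shows that $D_j\ge2$. Put
\[
B=\tfrac1\pi\log L,\qquad m(x)=\frac L{2\cosh\pi x}\asymp e^{\pi(B-|x|)},\qquad n(x)=\#\{j:\lambda_j\le x\},\qquad r(x)=n(x)-\int_{-\infty}^xm.
\]

\begin{lemma}\label{lem:loc}
We have $|r|\le C$ on $\R$, and $|\lambda_j|\le B+C$. Moreover $D_j=2\pi m(\lambda_j)+O(1)$ and $D_j\asymp m(\lambda_j)$.
\end{lemma}

\begin{proof}
The polynomial $\tau$ has no real zero. At such a zero $x$, the equations for $Q$ and $\widetilde Q$ would give $\Phi(x+i)=\Phi(x-i)$, whereas $\Im\Phi(x+i)<0$.

Let $Z(x)=\frac1{2\pi}\int_{-\infty}^xD$. Since $\tau Q=2\Re U$ and $(\arg U)'=-D/2$, we have $\tau Q=\pm2|U|\sin(\pi Z)$. So $Z$ takes integer values exactly at the roots, and it crosses them upwards because $D_j>0$. As $Z(-\infty)=0$, this gives $|n-Z|\le1$.

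By Fourier transform, $m+p_1*m=Lp_{1/2}$. Hence $Z=\int_{-\infty}^xm-p_1*r$, that is, $r+p_1*r=n-Z$. Since $1+e^{-|\omega|}$ does not vanish, Wiener's lemma gives $|r|\le C$. Differentiating, we find
\[
D(x)=2\pi m(x)-2\pi\int p_1(x-y)\,dr(y)=2\pi m(x)+O(1).
\]
For $x>B$, split the integral at $y=B$. On $y\le B$ integrate by parts, and on $y>B$ use $dr\ge-m\,dy$. This gives $D(x)\le C/(1+(x-B)^2)$. Since $D_j\ge2$, we conclude that $\lambda_j\le B+C$. The lower bound is symmetric. Finally $D_j\ge2$ and $m(\lambda_j)\ge c$, so $D_j\asymp m(\lambda_j)$.
\end{proof}

In particular $\lambda_M=B+O(1)$. For any fixed $C_0$, boundedly many roots satisfy $|\lambda_j|>B-C_0$, and these have $D_j\asymp1$. The measure
\[
w=\sum_j\frac{2\pi}{D_j}\,\delta_{\lambda_j}
\]
is close to Lebesgue measure on $[-B,B]$, in the following sense.

\begin{lemma}\label{lem:quad}
Let $J\subset[-B,B]$ be an interval of length at least $1$, and let $F$ be a $C^1$ function with values in a Banach space. With $F^*(x)=\sup_{|y-x|\le1}(\|F(y)\|+\|F'(y)\|)$,
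\[
\Big\|\int_JF\,dw-\int_JF\,dx\Big\|\lesssim\int_JF^*(x)\,e^{\pi(|x|-B)}\,dx.
\]
\end{lemma}

\begin{proof}
We have $2\pi/D_j=m(\lambda_j)^{-1}+O(m(\lambda_j)^{-2})$, and $O(m(x))$ roots lie within distance $1$ of $x\in[-B,B]$. So $dw$ may be replaced by $dn/m=dx+dr/m$. Integrate the last term by parts, using $|r|\le C$ and $|m'|\le\pi m$.
\end{proof}

\begin{lemma}\label{lem:v}
We have $\Sigma:=\sum_jv_j\asymp B$, and $\displaystyle D_jv_j\asymp\Big(\frac{1+|B+\lambda_j|}{1+|B-\lambda_j|}\Big)^{1/2}$.
\end{lemma}

\begin{proof}
Let $E=\bigcup_j[\widetilde\lambda_j,\lambda_j]$ and $\Xi=p_{1/2}*\one_E$, which takes values in $(0,1)$. Since $\log\Phi(u)=\int_E\frac{dy}{u-y}$,
\begin{equation}\label{eq:Xi}
\frac{\Phi(x+\ih)}{\Phi(x-\ih)}=e^{-2\pi i\Xi(x)},\qquad\log\Phi(x+i)=\int\frac{\Xi(y)\,dy}{x+\ih-y}.
\end{equation}
We claim that
\begin{equation}\label{eq:half}
\big|\Xi(x)-\tfrac12\one_{|x|\le B}\big|\lesssim\big(1+\big||x|-B\big|\big)^{-1}.
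\end{equation}
For $|x|>B$ this holds because $E\subset[-B-C,B+C]$. For $|x|\le B$, put
\[
\mathfrak a(x)=\frac{x^L\,Q(x+\frac{3i}2)}{(x+i)^L\,Q(x-\ih)},
\]
and define $\widetilde{\mathfrak a}$ from $\widetilde Q$ in the same way. The function $h(x)=\log\big|\frac{x+3i/2}{x-i/2}\big|$ has an integrable derivative, so Lemma \ref{lem:loc} gives
\[
\log|\mathfrak a(x)|=L\log\Big|\frac x{x+i}\Big|+h*m(x)+O(1)=L\log\big|\tanh\tfrac{\pi x}2\big|+O(1).
\]
In the last equality, both main terms have Fourier transform $-\pi L\tanh(\omega/2)/\omega$. Thus $|\mathfrak a(x)|\lesssim\exp(-e^{\pi(B-|x|)})$, and likewise for $\widetilde{\mathfrak a}$. Where these are small, the equations for $Q$ and $\widetilde Q$ at $x+\ih$ yield
\[
e^{-2\pi i\Xi(x)}=-\frac{1-\widetilde{\mathfrak a}(x)}{1-\mathfrak a(x)}.
\]
This proves \eqref{eq:half}.

Now $\Sigma=|E|=\int\Xi$. This is at most $2B+C$, and at least $cB$ by \eqref{eq:half}. Next insert \eqref{eq:half} into \eqref{eq:Xi}. The error is bounded by the Cauchy--Schwarz inequality, so
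\[
\log|\Phi(x+i)|=\frac12\log\Big|\frac{x+B+\ih}{x-B+\ih}\Big|+O(1).
\]
For $|x|\le B+C$, \eqref{eq:half} also shows that $-\arg\Phi(x+i)=\pi p_{1/2}*\Xi(x)$ lies in $[c,\pi-c]$. We conclude using \eqref{eq:Dv}.
\end{proof}

Finally, we put the determinants in operator form. Let $\mathsf k_x=p_{1/2}(\cdot-x)\in L^2(\R)$, and let $U_\gamma$ be the Fourier multiplier $e^{i\gamma\sgn\omega}$. Then $2\pi\langle\mathsf k_x,U_\gamma\mathsf k_y\rangle=K_\gamma(x-y)$. Set
\[
\cK_w=\int\mathsf k_x\otimes\mathsf k_x\,dw(x),\qquad\cK_b=\int_{-b}^b\mathsf k_x\otimes\mathsf k_x\,dx,\qquad\mathbf A=\Big(\frac{K_0(\lambda_j-\lambda_k)}{\sqrt{D_jD_k}}\Big)_{j,k}.
\]
With this notation,
\begin{equation}\label{eq:fred}
\det G_\gamma=\det(1+U_\gamma\cK_w)\prod_jD_j,\qquad|\det(1+U_\gamma\cK_b)|=\cW_\gamma(2b).
\end{equation}
The operator $\cK_w$ has the same nonzero spectrum as $\mathbf A$. By \eqref{eq:Dv} and the Perron--Frobenius theorem, $\mathbf A$ has simple top eigenvalue $1$. So $0\le\cK_w\le1$. Lemmas \ref{lem:loc} and \ref{lem:quad} give $\|\cK_w-\cK_B\|_1\lesssim1$. Since $\Re U_\gamma=\cos\gamma$, Lemma \ref{lem:pert} yields
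\begin{equation}\label{eq:acc}
|\det(1+U_\gamma\cK_w)|\asymp\cW_\gamma(2B)\qquad\text{for }\gamma\in\{0,\pi/2\}.
\end{equation}

\section{The one-arm probability}\label{sec:one}

By (RSW), it is enough to prove Theorem \ref{thm:main} for $N=L$ large and even.

\begin{proposition}\label{prop:one}
We have $\widetilde\pi_1(L)\asymp L^{-1/8}(\log L)^{-1/16}$.
\end{proposition}

\begin{proof}
Take $\alpha=\gamma=\pi/2$ in Theorem \ref{thm:det}. By \eqref{eq:fred}, \eqref{eq:acc} and Lemma \ref{lem:WH},
\[
\widetilde\pi_1(L)\asymp\frac{\cW_{\pi/2}(2B)}{\cW_0(2B)}\asymp e^{-\pi B/8}B^{-1/16}.\qedhere
\]
\end{proof}

To return to the plane, truncate the cylinder at heights $\pm H$, with $H\ge10L$. Let $\phi^{11}_H$ be the critical random-cluster measure in which each end is wired, the two ends being distinct. Let $\phi_H^{10}$ be the measure with a wired top and a dual-wired bottom. In terms of loops, the ends are closed by short arcs. Let $\cC$ now denote the event that the top is connected to the bottom. By the Perron--Frobenius theorem, $\phi^{11}_H[\,\cdot\,|\,\cC]$ converges to $\mu_0[\,\cdot\,|\,\cC]$ as $H\to\infty$.

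Put $u_H=\phi^{11}_H[\text{top}\lra\text{height }2L]$ and $R=\lfloor L/20\rfloor$. Boxes of the primal lattice are centred at height $0$, and $\Lambda_{4R}$ embeds in the cylinder. Two observations apply to both measures, uniformly in $H$ and $L$.

\begin{enumerate}
\item[(a)] Let $A$ depend on the edges of $\Lambda_{2R}$. Consider the event that $A$ occurs and that each end is joined, by a path of its own type, to the nearer of the heights $\pm2L$. By (Mix), reflection and self-duality, its probability is $\lesssim u_H^2\phi[A]$.
\item[(b)] Let $\mathcal U$ be the event that each of the bands $\pm[2L,3L]$ contains a non-contractible circuit of the type of the nearer end, and that the outermost such circuit is joined to that end. By FKG, (RSW) and (Mix), $\mathcal U$ has probability $\gtrsim u_H^2$. It can be verified by revealing only these circuits and the edges beyond them. Between the circuits there remains a random-cluster measure, in which each circuit is wired or dual-wired according to its type.
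\end{enumerate}

\begin{proof}[Proof of \eqref{eq:a1}]
Let $x$ be the primal vertex at the centre of the boxes. Under $\mu_0$, no loop surrounds $x$ exactly when $\cC$ occurs and $x$ belongs to the cluster joining the ends. Hence
\[
\widetilde\pi_1(L)=\tfrac12\lim_{H\to\infty}\phi^{11}_H[x\lra\text{top}\,|\,\cC].
\]
We claim that
\begin{equation}\label{eq:C}
\phi_H^{11}[\cC]\asymp u_H^2,\qquad\phi_H^{11}[\cC,\ x\lra\text{top}]\asymp u_H^2\,\pi_1(L).
\end{equation}
The upper bounds follow from (a). For the lower bounds, condition as in (b). By (RSW), with probability at least $c$ there is an open circuit around $\Lambda_R$ in $\Lambda_{2R}$ that is joined to both revealed circuits. By FKG and (Mix), adding an arm from $x$ to $\partial\Lambda_{2R}$ costs a factor $\gtrsim\pi_1(L)$. Thus $\widetilde\pi_1(L)\asymp\pi_1(L)$, and Proposition \ref{prop:one} concludes the proof.
\end{proof}

\section{The two-arm probability}\label{sec:two}

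\begin{proposition}\label{prop:two}
We have $\widetilde\pi_2(L)\asymp L^{-1/2}(\log L)^{1/4}$.
\end{proposition}

Lemma \ref{lem:pert} does not apply here, because $1-\cK_w$ is singular. We use instead the positive null vector $v$.

\begin{proof}
\emph{Step 1: an exact expression.} Let $[M-1]=\{1,\dots,M-1\}$. At $\alpha=\pi/2$, the symmetric matrix $G_\pi$ has kernel $\R v$. So $\adj G_\pi=\kappa\,vv^{\mathsf T}$, with $\kappa=\det(G_\pi)_{[M-1]}/v_M^2$. For $\alpha<\pi/2$, \eqref{eq:null} gives
\[
(\det G_{2\alpha})\,v=2\nu\sin(\alpha)\,\adj(G_{2\alpha})\one.
\]
Hence $\nu^{-1}\det G_{2\alpha}\to2\kappa\Sigma$ as $\nu\to0$. Since $\cos2\alpha=-1+\nu^2/2$ and $\cN\le M$, Theorem \ref{thm:det} yields
\begin{equation}\label{eq:pi2}
\widetilde\pi_2(L)=\frac{2\kappa\Sigma}{\det G_0}=\frac{2\Sigma}{D_Mv_M^2}\cdot\frac{\det(1-\mathbf A)_{[M-1]}}{\det(1+\cK_w)}.
\end{equation}
Here and below $\alpha=\pi/2$. The first factor is $\asymp1$ by Lemma \ref{lem:v}. In view of \eqref{eq:acc} and Lemma \ref{lem:WH}, it suffices to prove that
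\begin{equation}\label{eq:goal}
\det(1-\mathbf A)_{[M-1]}\asymp\cW_\pi(2B),
\end{equation}
because $\cW_\pi(2B)/\cW_0(2B)\asymp e^{-\pi B/2}B^{1/4}$.

\emph{Step 2: the inner roots.} Let $b=B-C_0$, where $C_0$ is a large constant, and let $I=\{j:|\lambda_j|\le b\}$. Put $\mathcal G=(1-\cK_b)^{-1}$. Expanding in powers of $\cK_b$ shows that $\langle\mathsf k_x,\mathcal G\mathsf k_x\rangle$ is a sum over $n\ge1$. Its $n$th term is the density at $x$ of the $n$-step Cauchy walk started at $x$, killed if an intermediate position leaves $[-b,b]$.

By the Sparre Andersen theorem, the walk started at $0$ stays negative for $n$ steps with probability $O(n^{-1/2})$. Its first step is below $-s$ with probability $\gtrsim(1+s)^{-1}$. It therefore stays below $s\ge0$ for $n$ steps with probability $O((1+s)n^{-1/2})$. Apply this to the first half of the walk, and bound the density of the second half by $C/n$. Summing over $n$ gives
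\[
\langle\mathsf k_x,\mathcal G\mathsf k_x\rangle\lesssim1+\big|b-|x|\big|.
\]
The same bound holds for $\partial_x\mathsf k_x$, since $|\partial_x\mathsf k_x|\le2\mathsf k_x$ and $\mathcal G$ preserves positivity. Now apply Lemma \ref{lem:quad} on $[-b,b]$, in trace norm, to $F(x)=\mathcal G^{1/2}\mathsf k_x\otimes\mathcal G^{1/2}\mathsf k_x$. With $\cK'=\int_{[-b,b]}\mathsf k_x\otimes\mathsf k_x\,dw$, we obtain
\[
\|\mathcal G^{1/2}(\cK'-\cK_b)\mathcal G^{1/2}\|_1\lesssim\int_{-b}^b(1+b-|x|)\,e^{\pi(|x|-B)}dx\lesssim e^{-\pi C_0}.
\]
The constants do not depend on $C_0$. Fix $C_0$ so that this norm is at most $\frac12$ and $M\notin I$. Then
\[
\det(1-\mathbf A)_I=\det(1-\cK')\asymp\det(1-\cK_b)=\cW_\pi(2b)\asymp\cW_\pi(2B).
\]

\emph{Step 3: the outer roots.} The set $J=[M-1]\setminus I$ has bounded size. Let $\Gamma$ be the inverse of $(1-\mathbf A)_{[M-1]}$, so that $\Gamma\ge1$. The identities of Jacobi and the inequality of Hadamard give
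\[
1\le\frac{\det(1-\mathbf A)_I}{\det(1-\mathbf A)_{[M-1]}}=\det\Gamma_J\le\prod_{j\in J}\Gamma_{jj}.
\]
It remains to bound $\Gamma_{jj}$ for $j\in J$. By \eqref{eq:Dv}, the matrix $(v_j(G_\pi)_{jk}v_k)$ is the Laplacian of the electrical network with conductances $v_jK_0(\lambda_j-\lambda_k)v_k$. Thus $\Gamma_{jj}=D_jv_j^2\,\mathcal R_j$, where $\mathcal R_j$ is the effective resistance between $j$ and $M$.

If $\lambda_j>b$, the direct edge gives $\mathcal R_j\lesssim(v_jv_M)^{-1}$. So $\Gamma_{jj}\lesssim1$ by Lemma \ref{lem:v}.

If $\lambda_j<-b$, then $D_jv_j^2\asymp1/B$, and we must show that $\mathcal R_j\lesssim B$. Fix a large constant $s_0>C_0$. For $s=s_0,2s_0,4s_0,\dots$ with $2s\le B$, let
\[
S_s^\pm=\{k:s\le B\mp\lambda_k<2s\}.
\]
Write $v(S)=\sum_{k\in S}v_k$. Lemmas \ref{lem:quad} and \ref{lem:v} give $v(S_s^-)\asymp s\sqrt{s/B}$ and $v(S_s^+)\asymp s\sqrt{B/s}$. Send a unit flow from $\{j\}$ through the sets $S_s^-$ in increasing order of $s$, then through the sets $S_s^+$ in decreasing order, and finally to $\{M\}$. Between consecutive sets $S$ and $S'$, send the amount $v_kv_{k'}/(v(S)v(S'))$ from $k\in S$ to $k'\in S'$. The energy of this step is at most
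\[
\frac{1+\max_{k\in S,k'\in S'}|\lambda_k-\lambda_{k'}|^2}{v(S)v(S')}.
\]
At scale $s$, this is $O(B/s)$ on the left and $O(s/B)$ on the right, and the middle step costs $O(1)$. The total energy is $O(B)$. Thomson's principle gives $\mathcal R_j\lesssim B$, which proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:a2}]
Take a vertical medial edge at height $0$, between a primal vertex $x$ and a dual vertex $x^*$. Under $\phi_H^{10}$, the event
\[
\cC'=\{x\lra\text{top},\ x^*\overset*\lra\text{bottom}\}
\]
says that there is exactly one non-contractible loop, and that it uses this edge. The two patterns of short arcs that may close the bottom are translates of each other. So the partition functions of $\phi_H^{10}$ and $\phi^{11}_H$ have ratio tending to $1$. For the same reason, at $\nu=0$ these patterns generate $\psi_0$ and $\psi_1$ with the same coefficient. Expanding \eqref{eq:parity} to first order in $\nu$, and using the reflection that exchanges the two ends, we get
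\[
\widetilde\pi_2(L)=\frac12\lim_{H\to\infty}\frac{\phi^{10}_H[\cC']}{\phi_H^{11}[\cC]}.
\]
By (a), $\phi_H^{10}[\cC']\lesssim u_H^2\pi_2(L)$. Conversely, condition as in (b). With probability $\gtrsim\pi_2(L)$ there are well-separated primal and dual arms from $x$ and $x^*$ to $\partial\Lambda_R$. By (RSW), they extend to the upper and lower circuits at bounded cost. Together with \eqref{eq:C}, this gives $\widetilde\pi_2(L)\asymp\pi_2(L)$. Apply Proposition \ref{prop:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heis}]
Take $\Omega=1$ and $\nu=2$. Up to additive and multiplicative constants, the Hamiltonian is the logarithmic derivative of $t(u)$ at $u=\frac i2$ \cite{KBI}. So $|\Psi\rangle$ is one of its eigenvectors. Its nonzero coefficients have sign $(-1)^{\#\{\text{down spins at even sites}\}}$. The ground state is unique, and it obeys this sign rule strictly in the sector of zero magnetisation \cite{LM}. The two vectors are thus not orthogonal, and $|\Psi\rangle$ is the ground state. By Section \ref{sec:spin},
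\[
(-1)^r\langle\sigma_0^z\sigma_r^z\rangle=\mu_2[\text{the vertical edges }0\text{ and }r\text{ lie on the same loop}].
\]
This event occurs exactly when the primal vertices beside the two edges are connected and the dual vertices beside them are dual-connected. Its probability is $\lesssim\pi_2(r)^2$ by (Mix), and $\gtrsim\pi_2(r)^2$ by separating and joining the arms. The claim follows from \eqref{eq:a2}.
\end{proof}

\section{The influence}\label{sec:delta}

\subsection{An exact identity}
The factor $\log L$ between $\pi_2$ and $\Delta$ is the eigenvalue $\Sigma$ of a conserved quantity.

\begin{proposition}\label{prop:charge}
We have $\widetilde\pi_2(L)=\Sigma\,\widetilde\Delta(L)$.
\end{proposition}

\begin{proof}
Take $\Omega=i\sigma^z$, so that $\nu=0$. Let $Y$ be the coefficient of $u^{L-2}$ in $t(u)$. Expanding $\cB_{\pi/2}Q=0$ at infinity shows that the corresponding coefficient of $\tau$ is $2\sum_j\lambda_j=\Sigma$. Let $|s\rangle$ be the image of $\psi_s$, and $\langle s|$ its analogue for the upper half-cylinder, normalised by $\langle s|s'\rangle=\one_{s=s'}$. By Section \ref{sec:loops},
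\[
Y|s\rangle=\Sigma\,|1-s\rangle,\qquad\langle s|Y=\Sigma\,\langle1-s|.
\]

Let $\widehat{\mathsf T}=\mathsf L_L\cdots\mathsf L_2$ and $\widehat t=\tr_0(\Omega\widehat{\mathsf T})$, and put $\vec S=\frac12\sum_{j\ge2}\vec\sigma_j$. Since $\mathsf L_j=u+\frac i2\vec\sigma_0\cdot\vec\sigma_j$,
\[
Y=\widehat Y+S^x\sigma_1^y-S^y\sigma_1^x.
\]
Here $\widehat Y$ is a coefficient of $\widehat t(u)$, so it commutes with $\widehat t$. The operator $\widehat{\mathsf T}$ commutes with $\vec S+\frac12\vec\sigma_0$. This gives $[S^x,\widehat t\,]=\tr_0(\sigma_0^y\widehat{\mathsf T})$ and $[S^y,\widehat t\,]=-\tr_0(\sigma_0^x\widehat{\mathsf T})$. Therefore
\begin{equation}\label{eq:comm}
[Y,\widehat t\,]=\tr_0\big(\widehat{\mathsf T}(\sigma_0^x\sigma_1^x+\sigma_0^y\sigma_1^y)\big)=\tr_0\big(\Omega\widehat{\mathsf T}\,[\sigma_0^z,\mathsf L_1]\big).
\end{equation}
We evaluate both sides at $u=0$, between $\langle0|$ and $|0\rangle$.

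The left-hand side gives $\Sigma(\langle1|\widehat t|0\rangle-\langle0|\widehat t|1\rangle)$. To pass from $t$ to $\widehat t$, one replaces $\mathsf L_1=\frac i2(\mathsf P+(\mathsf P-1))$ by $1=\mathsf P-(\mathsf P-1)$. This inserts the factor $\pm2i(2\omega_e-1)$, where $e$ is the primal edge at the first vertex of the row. Now $\langle1|t|0\rangle=\tau(0)$ and $\langle0|t|1\rangle=\tau(0)$ are the total weights of the two cases in which the ends are joined by a primal or by a dual cluster. The reflection in the first column exchanges these cases and changes the sign of $2\omega_e-1$. So the left-hand side has modulus $4\Sigma\,\tau(0)\widetilde\Delta(L)$.

The right-hand side is the difference of two copies of $\langle0|t|0\rangle$, with $\sigma^z$ inserted on the edge east or west of the first vertex. Here the two ends have opposite types, so the number of non-contractible loops is odd. Since $\tr\Omega=0$, a configuration contributes only if there is exactly one such loop and it uses the marked edge. This loop has weight $\pm\tr(\sigma^z\Omega)=\pm2i$, and its direction around the cylinder is fixed by the types of the ends. The two marked edges point in opposite directions, so the two terms add up.

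Let $\tau(0)\rho_{\rm e}$ and $\tau(0)\rho_{\rm w}$ be the total weights of the contributing configurations, with the non-contractible loop given weight $1$. The reflection in the first column exchanges east and west, and also the types of the ends. So \eqref{eq:parity} gives $\widetilde\pi_2(L)=\frac12(\rho_{\rm e}+\rho_{\rm w})$. The right-hand side thus has modulus $2\tau(0)(\rho_{\rm e}+\rho_{\rm w})=4\tau(0)\widetilde\pi_2(L)$.
\end{proof}

\subsection{From the cylinder to the plane}

\begin{lemma}\label{lem:cov}
For an edge $e$ at the centre of the boxes, the covariance under $\phi^{11}_H$ satisfies $\Cov(\omega_e,\one_\cC)\asymp u_H^2\Delta(L)$.
\end{lemma}

\begin{proof}
\emph{Upper bound.} If $A$ depends on the edges outside $\Lambda_r$, then comparison between boundary conditions gives $|\Cov(\omega_e,\one_A)|\le\Delta(r)\phi_H^{11}[A]$. Let $\cC_k$ be the event that the ends are connected without using an edge of $\Lambda_{2^k}$, and let $2^{k_0}\le R<2^{k_0+1}$. Partition $\cC$ into $\cC\setminus\cC_0$, the events $\cC_k\setminus\cC_{k+1}$ for $0\le k<k_0$, and $\cC_{k_0}$.

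The event $\cC_k\setminus\cC_{k+1}$ depends on the edges outside $\Lambda_{2^k}$. It forces four alternating arms from $\Lambda_{2^{k+1}}$ to $\partial\Lambda_{2R}$. By (a), its probability is $\lesssim u_H^2\pi_4(2^k,R)$. Similarly, $\cC\setminus\cC_0$ has probability $\lesssim u_H^2\pi_4(1,R)$, and $\cC_{k_0}$ has probability $\lesssim u_H^2$. Using (Piv),
\[
\Cov(\omega_e,\one_\cC)\lesssim u_H^2\sum_{k\le k_0}\Delta(2^k)\pi_4(2^k,R)\lesssim u_H^2\Delta(R).
\]

\emph{Lower bound.} Perform the exploration of (Flo). If it succeeds, reveal all the edges outside $\cF_{\rm in}$. Let $\mathcal D$ be the event that it succeeds and that, in the revealed configuration, one primal petal is connected to the top, the other is connected to the bottom, and the two ends are not connected.

We have $\phi_H^{11}[\mathcal D]\gtrsim u_H^2$. Indeed, condition as in (b). By (Mix), the exploration then succeeds with probability at least $c$. Given this, (RSW) provides three paths in disjoint tubes of $\cF_{\rm out}$, with probability at least $c$. Two are primal and join the primal petals to the two circuits. The third is dual and joins the dual petals by going around the cylinder.

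On $\mathcal D$, the configuration in $\cF_{\rm in}$ has law $\phi^\xi_{\cF_{\rm in}}$, and $\cC$ coincides with the event $A$ that the primal petals are connected in $\cF_{\rm in}$. The density of $\phi^{\xi'}_{\cF_{\rm in}}$ with respect to $\phi^\xi_{\cF_{\rm in}}$ is proportional to $1+3\cdot\one_A$. By (Flo),
\[
3\Cov_{\phi^\xi_{\cF_{\rm in}}}(\omega_e,\one_A)\ge\phi^{\xi'}_{\cF_{\rm in}}[\omega_e]-\phi^\xi_{\cF_{\rm in}}[\omega_e]\gtrsim\Delta(R).
\]
Finally, whenever an edge is revealed, the conditional expectations of $\omega_e$ and $\one_\cC$ move in the same direction, by monotonicity. The covariance is therefore at least the expectation of the conditional covariance at the end of the exploration. The latter is always nonnegative by FKG, and it is $\gtrsim\Delta(R)$ on $\mathcal D$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:a3}]
By symmetry, $\phi_H^{11}[\omega_e]\to\mu_2[\omega_e]=\frac12$ as $H\to\infty$. Lemma \ref{lem:cov} and \eqref{eq:C} then give
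\[
\widetilde\Delta(L)=2\lim_{H\to\infty}\frac{\Cov(\omega_e,\one_\cC)}{\phi^{11}_H[\cC]}\asymp\Delta(L).
\]
By Propositions \ref{prop:charge} and \ref{prop:two} and Lemma \ref{lem:v},
\[
\widetilde\Delta(L)=\widetilde\pi_2(L)/\Sigma\asymp L^{-1/2}(\log L)^{-3/4}.\qedhere
\]
\end{proof}

\end{document}
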